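\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\brac}[1]{\left( #1\right)}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}
\title[Roth's theorem, uniformly in the coefficients]{A bound for Roth's theorem that is uniform in the coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $c_1,c_2,c_3$ be automorphisms of an abelian group of order $N$ with $c_1+c_2+c_3=0$. We show that a set with only trivial solutions to $c_1x_1+c_2x_2+c_3x_3=0$ has size at most $N\exp(-(\log N)^{1/6-o(1)})$, with no dependence on the coefficients or on the structure of the group. For fixed integer or integer matrix coefficients, and in particular for three-term progressions, the same method gives the exponent $1/5-o(1)$.
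\end{abstract}
\maketitle

\section{Introduction}
Our subject is the equation
\begin{equation}\label{main}
c_1x_1+c_2x_2+c_3x_3=0,\qquad\text{where }c_1+c_2+c_3=0.
\end{equation}
We call a set \emph{solution-free} if its only solutions have $x_1=x_2=x_3$. Bloom \cite{Bl} proved that for non-zero integers $c_i$ a solution-free subset of $\{1,\ldots,N\}$ has size $O_{\mathbf c}(N(\log\log N)^4/\log N)$. We prove the following bound, which is independent of the equation.

\begin{theorem}\label{first}
Let $G$ be an abelian group of order $N\geq 16$ and let $c_1,c_2,c_3$ be automorphisms of $G$ with sum zero. Every solution-free $A\subset G$ satisfies
\[\abs{A}\ll N\exp\brac{-c\frac{(\log N)^{1/6}}{(\log\log N)^{1/3}}},\]
where $c>0$ and the implied constant are absolute.
\end{theorem}

For example, a subset of $\bbf_p$ of density $\exp(-(\log p)^{1/6-o(1)})$ contains an affine image of every three-element subset of $\bbf_p$. By the construction of Behrend \cite{Be} the exponent cannot exceed $1/2$. Some of the earlier bounds for the density of a solution-free set are as follows.

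\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & Density & Coefficients\\
\hline
Roth \cite{Ro} & $1/\log\log N$ & $(1,1,-2)$\\
\hline
Bloom \cite{Bl} & $(\log\log N)^4/\log N$ & fixed integers\\
\hline
Bloom and Sisask \cite{BS1} & $(\log N)^{-1-c}$ & $(1,1,-2)$\\
\hline
Pilatte \cite{Pi} & $(\log N)^{-1-c}$ & automorphisms\\
\hline
Kelley and Meka \cite{KM} & $\exp(-c(\log N)^{1/12})$ & $(1,1,-2)$\\
\hline
Bloom and Sisask \cite{BS3} & $\exp(-c(\log N)^{1/9})$ & $(1,1,-2)$\\
\hline
Jaber et al.\ \cite{JLLOS} & $\exp(-c(\log N)^{1/600})$ & automorphisms\\
\hline
Raghavan \cite{Ra} & $\exp(-(\log N)^{1/6-o(1)})$ & $(1,1,-2)$\\
\hline
\end{tabular}
\end{center}

The entry for \cite{JLLOS} is a consequence of the corners theorem proved there (see Section~\ref{secgen}), and it is the best previous bound known to us in the generality of Theorem~\ref{first}. Thus we raise the uniform exponent from $1/600$ to $1/6-o(1)$. In groups of bounded exponent the polynomial method \cite{EG} does much better, so the main interest is in groups such as $\bbz/p\bbz$.

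Over the integers the coefficients can grow rapidly with $N$ before the bound is affected.

\begin{theorem}\label{ints}
Let $c_1,c_2,c_3$ be non-zero integers with sum zero and let $H=\max\abs{c_i}$. If $N\geq16$ then every solution-free $A\subset\{1,\ldots,N\}$ satisfies
\[\abs{A}\ll N\exp\brac{-c\min\brac{\frac{(\log N)^{1/6}}{(\log\log N)^{1/3}},\frac{\log N}{\log H}}},\]
with absolute constants.
\end{theorem}

Some dependence on $H$ is unavoidable, since all of $\{1,\ldots,N\}$ is solution-free for $\mathbf c=(N,1,-N-1)$. When the coefficients are fixed we gain in the exponent, and they may be matrices.

\begin{theorem}\label{mats}
Let $c_1,c_2,c_3$ be non-singular $m\times m$ integer matrices with sum zero. If $N\geq 16$ then every solution-free $A\subset\{1,\ldots,N\}^m$ satisfies
\[\abs{A}\ll N^m\exp\brac{-c\frac{(\log N)^{1/5}}{(\log\log N)^{2/5}}},\]
with constants depending only on the matrices.
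\end{theorem}

The case $\mathbf c=(1,1,-2)$ improves the bound of \cite{Ra}. Taking the $c_i$ to be Gaussian integers, we obtain the same bound for subsets of $\{1,\ldots,N\}^2$ containing no similar copy of a given lattice triangle. We have not reached Behrend's exponent $1/2$ for any equation, and we have not been able to make the exponent $1/5$ uniform.

The proofs use a density increment. With arbitrary coefficients, each frequency that enters the argument produces new frequencies at every later step, and this costs a factor $L\approx\log(N/\abs{A})$ in the final rank. We recover that factor, up to a logarithm, by making each step cheaper. Ours introduces $O(L^3\log L)$ frequencies, against $O(L^4)$ in \cite{Ra}.

The saving comes from an almost-periodicity theorem in the tradition of Croot and Sisask \cite{CS}. The closest earlier result is the following one, in which $\mu_Y$ is the uniform probability measure on $Y$. The case $Y=W$ was found independently by Hosseini, Kelley and Lovett \cite{HKL}.

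\begin{theorem}[Fei \cite{Fe}]
Let $Y,W\subset\bbf_2^n$ have densities at least $e^{-K_1}$ and $e^{-K_2}$, where $K_1,K_2\geq2$. There is a subspace $V$ of codimension $O_\epsilon(K_1K_2^2)$ such that $\norm{\mu_Y\ast\mu_W\ast\mu_V-\mu_Y\ast\mu_W}_1\leq\epsilon$.
\end{theorem}

We shall prove, relative to a Bohr set in any finite abelian group, a statement which in this setting reads as follows.

\begin{theorem}\label{model}
The same conclusion holds with codimension $O_\epsilon(K_1K_2\log K_2)$.
\end{theorem}

An example in \cite{HKL} shows that this is sharp up to the logarithm when $K_1=K_2$. We apply it with $K_1\approx L$ and $K_2\approx L^2$, to a pair of sets produced by sifting twice.

\section{Notation and definitions}
Throughout, $G$ is a finite abelian group and $\widehat G$ is the group of homomorphisms $G\to\bbr/\bbz$. Norms and convolutions of functions on $G$ use the counting measure. We write $e(\theta)=e^{2\pi i\theta}$ and
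\[\widehat f(\gamma)=\sum_xf(x)e(\gamma(x)),\qquad \tau_tf(x)=f(x-t),\qquad \tilde f(x)=f(-x).\]
A \emph{measure} is always a probability measure on $G$, and $\nu^{\ast k}$ is a $k$-fold convolution. For $0<\alpha\leq1$ we put $\mathcal L(\alpha)=2+\log(1/\alpha)$. Implied constants are absolute unless we say otherwise.

We write $\mathrm H$ for Shannon entropy, $\mathrm I$ for mutual information and $\mathrm D$ for Kullback--Leibler divergence, all with natural logarithms. We use the standard inequalities
\begin{equation}\label{pinsker}
\norm{\mu-\mu'}_1^2\leq 2\mathrm D(\mu\Vert\mu')\qquad\text{and}\qquad \bigl\lVert\sqrt\mu-\sqrt{\mu'}\bigr\rVert_2^2\leq \mathrm D(\mu\Vert\mu').
\end{equation}
The \emph{growth} of a measure $\mu$ under a measure $\xi$ is
\[\kappa(\mu,\xi)=\mathrm H(\mu\ast\xi)-\mathrm H(\mu).\]
If $y$ and $b$ are independent with laws $\mu$ and $\xi$ then
\begin{equation}\label{growth}
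\kappa(\mu,\xi)=\mathrm I(b;y+b)=\sum_t\xi(t)\,\mathrm D(\tau_t\mu\Vert\mu\ast\xi)\geq0.
\end{equation}
Hence $\kappa(\mu,\xi)\leq\kappa(\mu,\xi\ast\xi')$, and data processing gives $\kappa(\mu\ast\mu',\xi)\leq\kappa(\mu,\xi)$. In particular the sequence $k\mapsto\mathrm H(\mu\ast\nu^{\ast k})$ is non-decreasing and concave. Since entropy is concave, so is $\xi\mapsto\kappa(\mu,\xi)$.

The Bohr set with non-empty frequency set $\Gamma\subset\widehat G$ and width $\rho:\Gamma\to(0,1]$ is
\[B=\{x\in G:\norm{\gamma(x)}_{\bbr/\bbz}\leq\rho(\gamma)\text{ for all }\gamma\in\Gamma\}.\]
Its rank is $d=\abs\Gamma$. We regard $\Gamma$ and $\rho$ as part of the data, and put $\rho=1$ outside $\Gamma$. The dilate $B(\delta)$ is obtained by multiplying the widths on $\Gamma$ by $\delta$, so that $B(\delta)+B(\delta')\subset B(\delta+\delta')$. We call $B$ \emph{regular} if
\[\bigl\lvert\,\abs{B(1+\delta)}-\abs B\,\bigr\rvert\leq100d\abs\delta\abs B\qquad\text{whenever }\abs\delta\leq1/(100d).\]
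We need two standard facts, whose proofs in \cite[Section 4.4]{TV} apply unchanged to variable widths. The first is that $B(\delta)$ is regular for some $\delta\in[1/2,1]$. The second is that
\begin{equation}\label{size}
\abs B\geq\abs G\prod_{\gamma\in\Gamma}\rho(\gamma).
\end{equation}

An \emph{$(n,\theta)$-refinement} of $B$ is a Bohr set with frequency set $\Gamma\cup\Lambda$, where $\abs\Lambda\leq n$, whose width $\rho^*$ satisfies $\theta\rho\leq\rho^*\leq\rho$ on $\widehat G$. When refinements are composed the parameters $n$ add and the parameters $\theta$ multiply.

\section{Entropy and resampling}
Here we show that a convolution is close to a measure with very small growth under some measure of large entropy. The first lemma is a form of Croot--Sisask sampling. The resampling distribution and the square-root dependence on $k$ are due to Fei \cite{Fe}, who works with $L^p$ norms and martingales.

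\begin{lemma}\label{resample}
Let $\mu$ and $\xi$ be measures and let $j\geq1$ be an integer. There is a random measure $\xi'$, supported on the support of $\xi$, such that
\begin{equation}\label{cost}
\bbe\,\mathrm H(\xi')\geq\mathrm H(\xi)-j\kappa(\mu,\xi),
\end{equation}
and such that $\nu=\bbe\,\xi'\ast\tilde{\xi'}$ satisfies, for every measure $\zeta$ and integer $k\geq1$,
\begin{equation}\label{error}
\norm{\zeta\ast\mu\ast\nu^{\ast k}-\zeta\ast\mu}_1\leq\brac{\frac{2k}{j}\,\kappa(\zeta,\nu^{\ast k})}^{1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Take independent $b,y_1,\ldots,y_j$, where $b$ has law $\xi$ and each $y_i$ has law $\mu$. Let $S=(b+y_1,\ldots,b+y_j)$ and let $\xi'$ be the conditional law of $b$ given $S$. Then
\[\mathrm H(\xi)-\bbe\,\mathrm H(\xi')=\mathrm I(b;S)=\mathrm H(S)-j\mathrm H(\mu)\leq j\kappa(\mu,\xi),\]
which is \eqref{cost}.

Let $b'$ be a conditionally independent copy of $b$ given $S$, and put $t=b'-b$ and $y_i'=y_i-t$. The law of $t$ is $\nu$. Since $S=(b'+y_1',\ldots,b'+y_j')$ and $(b',S)$ has the same law as $(b,S)$, the $y_i'$ are independent with law $\mu$.

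Now let $z$ have law $\zeta$ and be independent of all these variables. Given $t$, the variable $z+t$ is independent of $(y_1',\ldots,y_j')$. The independence of the $y_i'$ and data processing give
\[\sum_{i=1}^j\mathrm I(z+t;y_i')\leq\mathrm I(z+t;y_1',\ldots,y_j')\leq\mathrm I(z+t;t)=\kappa(\zeta,\nu).\]
By \eqref{pinsker}, for some $i$ the law of $(z+t,y_i')$ is within $(2\kappa(\zeta,\nu)/j)^{1/2}$ in $\ell^1$ of the product of $\zeta\ast\nu$ and $\mu$. The sum of the two coordinates is $z+y_i$, which has law $\zeta\ast\mu$. Therefore
\[\norm{\zeta\ast\nu\ast\mu-\zeta\ast\mu}_1\leq(2\kappa(\zeta,\nu)/j)^{1/2}.\]
We apply this to $\zeta\ast\nu^{\ast l}$ for $0\leq l<k$ and add. As $\sum_{l<k}\kappa(\zeta\ast\nu^{\ast l},\nu)=\kappa(\zeta,\nu^{\ast k})$, the Cauchy--Schwarz inequality gives \eqref{error}.
\end{proof}

The lemma allows us to replace $\mu$ by $\mu\ast\nu^{\ast k}$, whose growth under $\nu$ is of order $1/k$. By \eqref{cost}, samples from this new measure are correspondingly cheap, so we can repeat the process with twice as many samples at about the same price. The idea of feeding small growth back into Croot--Sisask sampling goes back to Konyagin; see \cite{Sa2}.

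\begin{theorem}\label{smooth}
Let $r,J\geq1$ be integers and let $Z\subset G$ be a symmetric set containing $0$. Suppose that the measures $\zeta$ and $\mu$ satisfy $\kappa(\zeta,\sigma)\leq K_1$ and $\kappa(\mu,\sigma)\leq K_2$ for every measure $\sigma$ on the $2^{r+1}$-fold sumset of $Z$. Then there are a measure $\pi$ and a measure $\xi$ on $Z$ such that
\[\norm{\pi-\zeta\ast\mu}_1\leq\brac{\frac{8rK_1}{J}}^{1/2},\qquad \mathrm H(\xi)\geq\log\abs Z-3JK_2,\qquad\kappa(\pi,\xi)\leq\frac{3K_2}{2^r}.\]
\end{theorem}
\begin{proof}
We construct measures $\zeta_i,\mu_i,\xi_i$ for $0\leq i\leq r$, with $\xi_i$ supported on $Z$, and keep track of
\[\Phi_i=\log\abs Z-\mathrm H(\xi_i)+2^iJ\kappa(\mu_i,\xi_i).\]
We start from $\zeta_0=\zeta$, $\mu_0=\mu$ and $\xi_0=\mu_Z$, so that $\Phi_0\leq JK_2$.

At stage $i$ put $k=2^i$ and apply Lemma~\ref{resample} to $\mu_i$ and $\xi_i$ with $j=kJ$, obtaining $\xi'$ and $\nu_i$. Define
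\[\zeta_{i+1}=\zeta_i\ast\nu_i^{\ast k}\qquad\text{and}\qquad\mu_{i+1}=\mu_i\ast\nu_i^{\ast k},\]
and let $a_i=\mathrm H(\zeta_{i+1})-\mathrm H(\zeta_i)$ and $b_i=\mathrm H(\mu_{i+1})-\mathrm H(\mu_i)$. Concavity in the number of convolutions gives
\[\kappa(\zeta_i,\nu_i^{\ast2k})\leq2a_i\qquad\text{and}\qquad\kappa(\mu_{i+1},\nu_i)\leq b_i/k.\]
The first of these and \eqref{error} show that
\begin{equation}\label{onestage}
\norm{\zeta_{i+1}\ast\mu_{i+1}-\zeta_i\ast\mu_i}_1\leq(8a_i/J)^{1/2}.
\end{equation}
The second shows that
\[\bbe\,\kappa(\mu_{i+1},\xi')\leq\bbe\,\kappa(\mu_{i+1},\xi'\ast\tilde{\xi'})\leq\kappa(\mu_{i+1},\nu_i)\leq b_i/k.\]
Together with \eqref{cost} this yields
\[\bbe\brac{\log\abs Z-\mathrm H(\xi')+2kJ\kappa(\mu_{i+1},\xi')}\leq\Phi_i+2Jb_i.\]
We may therefore choose for $\xi_{i+1}$ a value of $\xi'$ with $\Phi_{i+1}\leq\Phi_i+2Jb_i$.

Each $\nu_i$ is supported on $Z+Z$, so the convolution of all the $\nu_i^{\ast2^i}$ with $i<r$ is supported on the $2^{r+1}$-fold sumset of $Z$. Hence $\sum a_i\leq K_1$ and $\sum b_i\leq K_2$, and so $\Phi_r\leq3JK_2$. Take $\pi=\zeta_r\ast\mu_r$ and $\xi=\xi_r$. The first claim follows from \eqref{onestage} and the Cauchy--Schwarz inequality. The other two follow from the bound on $\Phi_r$, because $\mathrm H(\xi)\leq\log\abs Z$ and $0\leq\kappa(\pi,\xi)\leq\kappa(\mu_r,\xi)$.
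\end{proof}

\section{Bohr sets of almost-periods}
To pass from $\xi$ to a Bohr set we use the local form, due to Sanders \cite{Sa1}, of Chang's lemma \cite{Ch}. We include a proof because our hypothesis is one on entropy.

\begin{lemma}\label{chang}
Let $B$ be a regular Bohr set of rank $d$, let $K\geq1$ and let $0<\epsilon\leq1$. Suppose that $\xi$ is a measure on $B$ with $\mathrm H(\xi)\geq\log\abs B-K$, and put $\Delta=\{\gamma:\lvert\widehat\xi(\gamma)\rvert\geq1/2\}$. There is an $(O(K),\Omega(\epsilon/(d^2K)))$-refinement $B^*$ of $B$ such that $\abs{1-e(\gamma(t))}\leq\epsilon$ for all $\gamma\in\Delta$ and $t\in B^*$.
\end{lemma}
\begin{proof}
Let $n=\lceil16(K+2)\rceil$, and choose $\delta$ between $1/(200dn)$ and $1/(100dn)$ so that $B'=B(\delta)$ is regular. Put
\[\omega=\mu_{B(1+n\delta)}\ast\mu_{B'}^{\ast n}\qquad\text{and}\qquad\Sigma=\{\gamma:\abs{\widehat{\mu_{B'}}(\gamma)}\geq1/2\}.\]
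On $B$ we have $\omega=1/\abs{B(1+n\delta)}\geq1/(2\abs B)$, and outside $\Sigma$ we have $\abs{\widehat\omega}\leq2^{-n}$. Let $\Lambda\subset\Delta$ be maximal subject to the condition that no non-trivial combination of its elements with coefficients in $\{-1,0,1\}$ lies in $\Sigma$.

Suppose that $\Lambda$ contains distinct elements $\gamma_1,\ldots,\gamma_n$. Choose phases $\theta_i$ for which $\cos2\pi(\gamma_i(x)-\theta_i)$ has mean at least $1/2$ under $\xi$, and let
\[R(x)=\prod_{i=1}^n\brac{1+\tfrac14\cos2\pi(\gamma_i(x)-\theta_i)}.\]
Expanding the product shows that $\sum_xR(x)\omega(x)\leq1+(5/4)^n2^{-n}\leq2$, and so $\sum_{x\in B}R(x)\leq4\abs B$. By Jensen's inequality,
\[\sum_x\xi(x)\log R(x)\leq\log(4\abs B)-\mathrm H(\xi)<K+2.\]
Since $\log(1+u)\geq u-u^2$ for $\abs u\leq1/4$, the left-hand side is at least $n/16$. This is a contradiction, so $\abs\Lambda<n$.

The set $\Sigma$ is symmetric and contains $0$. By maximality, every $\gamma\in\Delta$ is the sum of some $\sigma\in\Sigma$ and a combination of $\Lambda$ with coefficients in $\{-1,0,1\}$. If $\delta'=\epsilon/(800d)$ and $t\in B'(\delta')$ then regularity gives
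\[\abs{1-e(\sigma(t))}\leq2\norm{\tau_t\mu_{B'}-\mu_{B'}}_1\leq400d\delta'=\epsilon/2.\]
We take $B^*$ to be the intersection of $B'(\delta')$ with the Bohr set of constant width $\epsilon/(4\pi n)$ on $\Lambda$.
\end{proof}

We can now prove the almost-periodicity theorem. The device of applying Parseval's identity to the square root of a measure is taken from \cite{HKL}.

\begin{theorem}\label{ap}
Let $B$ be a Bohr set of rank $d$, let $K_1,K_2\geq2$ and let $0<\epsilon\leq1/2$. Suppose that $Y,W\subset G$ are non-empty, with $\abs{Y+B}\leq e^{K_1}\abs Y$ and $\abs{W+B}\leq e^{K_2}\abs W$. There is a regular $(n,\theta)$-refinement $B^*$ of $B$, where
\[n\ll\epsilon^{-2}K_1K_2\log(K_2/\epsilon)\qquad\text{and}\qquad\theta\geq\brac{\frac{\epsilon}{dK_1K_2}}^{O(1)},\]
such that $\norm{\tau_t(\mu_Y\ast\mu_W)-\mu_Y\ast\mu_W}_1\leq\epsilon$ for every $t\in B^*$.
\end{theorem}
\begin{proof}
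Let $r$ be least with $3K_22^{-r}\leq\epsilon^2/200$, and let $J=\lceil128rK_1\epsilon^{-2}\rceil$. Choose $\delta\in[2^{-r-2},2^{-r-1}]$ so that $Z=B(\delta)$ is regular. The $2^{r+1}$-fold sumset of $Z$ lies in $B$, and the entropy of a measure is at most the logarithm of the size of its support. So Theorem~\ref{smooth} applies to $\mu_Y$ and $\mu_W$, and gives $\pi$ and $\xi$ with
\[\norm{\pi-\mu_Y\ast\mu_W}_1\leq\epsilon/4,\qquad\mathrm H(\xi)\geq\log\abs Z-3JK_2,\qquad\kappa(\pi,\xi)\leq\epsilon^2/200.\]

Let $\psi=\sqrt\pi$. The mean square distance from a random vector to a point is least when the point is the mean. Hence \eqref{pinsker} and \eqref{growth} give
\begin{align*}
\frac1{\abs G}\sum_\gamma\lvert\widehat\psi(\gamma)\rvert^2\bigl(1-\lvert\widehat\xi(\gamma)\rvert^2\bigr)
&=\sum_t\xi(t)\norm{\tau_t\psi-\psi\ast\xi}_2^2\\
&\leq\sum_t\xi(t)\bigl\lVert\tau_t\psi-\sqrt{\pi\ast\xi}\bigr\rVert_2^2\leq\frac{\epsilon^2}{200}.
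\end{align*}
The frequencies with $\lvert\widehat\xi(\gamma)\rvert<1/2$ therefore contribute at most $\epsilon^2/150$ to $\norm\psi_2^2=1$. Apply Lemma~\ref{chang} to $Z$ and $\xi$, with $K=3JK_2$ and with $\epsilon/8$ in place of $\epsilon$, and shrink the result by a factor in $[1/2,1]$ to get a regular $B^*$. For $t\in B^*$, Parseval's identity gives
\[\norm{\tau_t\psi-\psi}_2^2\leq\frac{\epsilon^2}{64}+\frac{4\epsilon^2}{150}\leq\frac{\epsilon^2}{16}.\]
Thus $\norm{\tau_t\pi-\pi}_1\leq\norm{\tau_t\psi-\psi}_2\norm{\tau_t\psi+\psi}_2\leq\epsilon/2$, and the triangle inequality finishes the proof.
\end{proof}

Theorem~\ref{model} follows on taking $B=G=\bbf_2^n$ and averaging over $t$ in the common kernel of the frequencies of $B^*$.

\section{The density increment}
We follow the strategy of Kelley and Meka \cite{KM}, in the bipartite form of Kelley, Lovett and Meka \cite{KLM} and relative to Bohr sets as in \cite{BS2}. Raghavan \cite{Ra} observed that the absence of a density increment itself controls boundary errors, so that widths need never shrink by a power of the density. We use this idea too. In this section $\norm{F}_{(p)}=(\bbe_{x,y\in B'}\abs{F(x,y)}^p)^{1/p}$.

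\begin{lemma}\label{unbalance}
Let $(u_x)$ and $(v_x)$ be families of vectors in a real inner product space, indexed by a finite set $B'$, and let $p\geq2$ be even. If $\norm{\langle u_x,v_y\rangle}_{(p)}\geq0.48$ then $\norm{1+\langle w_x,w_y\rangle}_{(3p)}\geq1.12$ for $w=u$ or for $w=v$.
\end{lemma}
\begin{proof}
We have $\bbe\langle u_x,v_y\rangle^p=\langle\bbe u_x^{\otimes p},\bbe v_y^{\otimes p}\rangle$. By the Cauchy--Schwarz inequality, one of the two choices of $w$ has $\bbe\langle w_x,w_y\rangle^p\geq0.48^p$. Every moment $\bbe\langle w_x,w_y\rangle^k=\norm{\bbe w_x^{\otimes k}}^2$ is non-negative, so
\[\bbe(1+\langle w_x,w_y\rangle)^{3p}\geq\binom{3p}p0.48^p\geq1.44^p\geq1.12^{3p}.\qedhere\]
\end{proof}

For the rest of the section $B$ is a regular Bohr set of rank $d$, and $B'=B(\delta)$ is regular with
\begin{equation}\label{delta}
10^{-7}d^{-1}\leq\delta\leq10^{-6}d^{-1}.
\end{equation}
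We fix $0<\alpha\leq1$ and put $L=\mathcal L(\alpha)$. For any $A\subset G$ and $x,y\in B'$ let
\[F_A(x,y)=\alpha^{-2}\,\bbe_{s\in B}1_A(x+s)1_A(y+s).\]
The first sifting produces a set on which $F_A$ is large on average.

\begin{lemma}\label{sift1}
If $r\geq1$ is an integer and $\norm{F_A}_{(r)}\geq1.11$, then some $X\subset B'$ satisfies $\abs X\geq\alpha^{r+1}\abs{B'}/10$ and $\bbe_{x,y\in X}F_A(x,y)\geq1.1$.
\end{lemma}
\begin{proof}
By monotonicity of norms $\bbe F_A^{r+1}\geq1.11\,\bbe F_A^r$, and so $\bbe F_A^r(F_A-1.1)\geq0.01$. For $\mathbf s\in B^r$ let $X_{\mathbf s}=B'\cap(A-s_1)\cap\cdots\cap(A-s_r)$. Then
\[F_A(x,y)^r=\alpha^{-2r}\,\bbe_{\mathbf s}1_{X_{\mathbf s}}(x)1_{X_{\mathbf s}}(y).\]
Hence some non-empty $X=X_{\mathbf s}$ satisfies
\[\alpha^{-2r}\mu_{B'}(X)^2\brac{\bbe_{x,y\in X}F_A(x,y)-1.1}\geq0.01.\]
Both claims follow, since $F_A\leq\alpha^{-2}$.
\end{proof}

The second sifting uses only boundedly many translates. It gives one set whose density is a fixed power of $\alpha$, however sparse $X$ may be.

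\begin{lemma}\label{sift2}
Let $M\geq L$. Suppose that $X\subset B'$ satisfies $\abs X\geq e^{-M}\abs{B'}$ and $\bbe_{x,y\in X}F_A(x,y)\geq1.1$. Then $A$ has density at least $1.01\alpha$ on a translate of some regular $(O(LM\log M),(dM)^{-O(1)})$-refinement of $B$.
\end{lemma}
\begin{proof}
Replacing $A$ by $A\cap B(1+\delta)$ does not change $F_A$, so we assume that $A\subset B(1+\delta)$. The function
\[g(s)=\alpha^{-1}\bbe_{x\in X}1_A(s+x)\]
is then supported on $B(1+2\delta)$, which has size at most $2\abs B$. Our hypothesis says that $\bbe_{s\in B}g(s)^2\geq1.1$. With $l=400$ it follows that $\sum_sg(s)^l\geq1.04^l\abs B$. So the measure $\varpi$ proportional to $g^l$ gives the set $E=\{s:g(s)<1.02\}$ mass
\[\varpi(E)\leq2(1.02/1.04)^l\leq10^{-3}.\]

For $\mathbf t\in\{0\}\times G^{l-1}$ and $S\subset G$ write $S_{\mathbf t}=\bigcap_{i=1}^l(S-t_i)$, and note that $\sum_{\mathbf t}\abs{S_{\mathbf t}}=\abs S^l$. The quantity $(\alpha\abs Xg(s))^l$ counts the tuples $(x_1,\ldots,x_l)\in X^l$ with $s+x_i\in A$ for all $i$. Sorting these tuples according to $t_i=x_i-x_1$, we find that
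\[\varpi=\sum_{\mathbf t}\frac{\abs{A_{\mathbf t}}\abs{X_{\mathbf t}}}{T}\,\mu_{A_{\mathbf t}}\ast\mu_{-X_{\mathbf t}},\qquad\text{where }T=(\alpha\abs X)^l\sum_sg(s)^l\geq(\alpha\abs X)^l\abs B.\]

Choose $\mathbf t$ with probability $\abs{A_{\mathbf t}}\abs{X_{\mathbf t}}/T$, and let $B''=B'(\delta)$. We have $A_{\mathbf t}+B''\subset B(1+2\delta)$ and $X_{\mathbf t}+B''\subset(B'(1+\delta))_{\mathbf t}$. Regularity therefore gives
\[\bbe\frac{\abs{A_{\mathbf t}+B''}}{\abs{A_{\mathbf t}}}\leq\frac{2\abs B\abs X^l}T\leq2\alpha^{-l},\qquad\bbe\frac{\abs{X_{\mathbf t}+B''}}{\abs{X_{\mathbf t}}}\leq\frac{2\abs B(2\abs{B'})^l}T\leq2\brac{\frac{2e^M}\alpha}^l.\]
By Markov's inequality there is a $\mathbf t$ for which $Y=A_{\mathbf t}$ and $W=-X_{\mathbf t}$ are non-empty and satisfy
\[\abs{Y+B''}\leq e^{O(L)}\abs Y,\qquad\abs{W+B''}\leq e^{O(M)}\abs W,\qquad\mu_Y\ast\mu_W(E)\leq0.004.\]

Theorem~\ref{ap}, applied to $B''$ with $\epsilon=0.01$, gives a refinement $B^*$ of the required kind with $\mu_Y\ast\mu_W\ast\mu_{B^*}(E)\leq0.009$. The mean of $g$ under this measure is at least $0.991\cdot1.02>1.01$. This mean is an average of the quantities $\alpha^{-1}\abs{A\cap(w+B^*)}/\abs{B^*}$ over $w\in G$, and the lemma follows.
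\end{proof}

From now on $\eta=10^{-3}$.

\begin{theorem}\label{increment}
Let $A_1,A_2,A_3\subset G$ satisfy
\[\mu_B(A_1)\geq(1-3\eta)\alpha,\qquad\mu_B(A_2)\geq(1-3\eta)\alpha,\qquad\mu_{B'}\ast\mu_{B'}(A_3)\geq\alpha/2.\]
Then at least one of the following holds.
\begin{enumerate}
\item At least $\alpha^3\abs B\abs{B'}/8$ pairs $(a_1,a_2)\in A_1\times A_2$ have $a_1+a_2\in A_3$.
\item One of $A_1$ and $A_2$ has density at least $(1+\eta)\alpha$ on a translate of a regular $(O(L^3\log L),(dL)^{-O(1)})$-refinement of $B$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that both fail. For $i=1,2$ and $x\in B'$ let $m_i(x)=\alpha^{-1}\mu_B(A_i-x)$. We claim that
\begin{equation}\label{means}
1-4\eta\leq m_i(x)\leq1+\eta.
\end{equation}
The upper bound holds because $B$ is one of the refinements allowed in (2). So is $B'$, and hence $A_i$ has density at most $2\alpha$ on each translate of $B'$. Let $S=B\setminus B(1-\delta)$. Every point of $S$ lies in exactly $\abs{B'}$ of the translates $w+B'$ with $w\in S+B'$, so
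\[\abs{A_i\cap S}\leq2\alpha\abs{S+B'}\leq2\alpha\abs{B(1+\delta)\setminus B(1-2\delta)}\leq600d\delta\alpha\abs B\leq\eta\alpha\abs B.\]
Since $x+B\supset B(1-\delta)$, the lower bound in \eqref{means} follows.

For $x,y\in B'$ put
\[P(x,y)=\alpha^{-2}\,\bbe_{s\in B}1_{A_1}(x+s)1_{A_2}(y-s).\]
A given pair $(x+s,y-s)$ arises from at most $\abs{B'}$ triples $(x,y,s)$. The failure of (1) therefore implies that $\bbe_{x,y\in B'}1_{A_3}(x+y)P(x,y)<\alpha/8$. As $x+y\in A_3$ with probability at least $\alpha/2$, we have $P(x,y)<1/2$ with probability at least $\alpha/4$.

Define vectors in $L^2(\mu_B)$ by
\[u_x(s)=\alpha^{-1}1_{A_1}(x+s)-m_1(x)\qquad\text{and}\qquad v_y(s)=\alpha^{-1}1_{A_2}(y-s)-m_2(y).\]
Because $B$ is symmetric, they all have mean zero, and
\begin{align*}
P(x,y)&=m_1(x)m_2(y)+\langle u_x,v_y\rangle,\\
F_{A_1}(x,y)&=m_1(x)m_1(y)+\langle u_x,u_y\rangle,\\
F_{A_2}(x,y)&=m_2(x)m_2(y)+\langle v_x,v_y\rangle.
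\end{align*}
By \eqref{means}, each of the three products of means is within $0.01$ of $1$. Let $p$ be the least even integer exceeding $100\log(4/\alpha)$. Then
\[\norm{\langle u_x,v_y\rangle}_{(p)}\geq0.49(\alpha/4)^{1/p}\geq0.48,\]
and Lemma~\ref{unbalance} gives $\norm{F_{A_i}}_{(3p)}\geq1.11$ for $i=1$ or $i=2$. Lemma~\ref{sift1} with $r=3p$ supplies the hypotheses of Lemma~\ref{sift2} with $M=O(L^2)$. Thus (2) holds, which is a contradiction.
\end{proof}

\section{Arbitrary coefficients}\label{secgen}
Let $c_1,c_2,c_3$ be automorphisms of $G$ with sum zero. As in \cite{Pi} we normalise one coefficient. With $\lambda=-c_3^{-1}c_1$, equation \eqref{main} becomes
\[\lambda x_1+(1-\lambda)x_2=x_3,\]
and $\lambda$ and $1-\lambda$ are commuting automorphisms. Let $\Upsilon(A)$ be the number of solutions in $A$, so that $\Upsilon(A)=\abs A$ when $A$ is solution-free. This count is unchanged when we translate $A$, or apply to it an automorphism that commutes with $\lambda$. (If $A$ is solution-free then $\{(x,y):(1-\lambda)x-\lambda y\in A\}$ is a corner-free subset of $G^2$ of the same density. This explains the entry for \cite{JLLOS} in the introduction.)

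The next lemma is the step that we iterate, both here and in the following section.

\begin{lemma}\label{step}
Let $B$ be a regular Bohr set of rank $d$, let $\mu_B(A)\geq\alpha>0$, and put $L=\mathcal L(\alpha)$. Suppose that $\tilde B$ is a Bohr set of rank $\tilde d$, and that $u$ is an automorphism commuting with $\lambda$, such that
\begin{equation}\label{closure}
u\lambda^a\tilde B\subset B(10^{-6}/d)\qquad\text{for }a=0,1,2.
\end{equation}
Then there is a regular $(O(L^3\log L),(\tilde dL)^{-O(1)})$-refinement $B^*$ of $\tilde B$ such that either $\Upsilon(A)\geq\alpha^3\abs{B^*}^2/8$, or some $A^*\subset G$ has $\Upsilon(A^*)=\Upsilon(A)$ and $\mu_{B^*}(A^*)\geq(1+\eta)\alpha$.
\end{lemma}
\begin{proof}
After shrinking by a factor in $[1/2,1]$ we may assume that $\tilde B$ is regular. Let $\tilde B'$ be a regular dilate of it as in \eqref{delta}, with $\tilde d$ in place of $d$. The automorphisms
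\[u_1=u(1-\lambda),\qquad u_2=u\lambda,\qquad u_3=u\lambda(1-\lambda)\]
commute with $\lambda$, and by \eqref{closure} they map $\tilde B$ into $B(2\cdot10^{-6}/d)$. For $x\in G$ let $A_i(x)=u_i^{-1}(A-x)$, so that $\Upsilon(A_i(x))=\Upsilon(A)$. Since
\[\lambda(x+u_1a_1)+(1-\lambda)(x+u_2a_2)=x+u_3(a_1+a_2),\]
at most $\Upsilon(A)$ pairs in $A_1(x)\times A_2(x)$ have their sum in $A_3(x)$.

Put $\sigma_1=\sigma_2=\mu_{\tilde B}$ and $\sigma_3=\mu_{\tilde B'}\ast\mu_{\tilde B'}$. All three measures are supported on $\tilde B$. With $B^+=B(1+2\cdot10^{-6}/d)$ we have, for each $i$,
\[\sum_{x\in B^+}\sigma_i(A_i(x))\geq\abs{A\cap B}\geq(1-2\cdot10^{-4})\alpha\abs{B^+}.\]
We can therefore fix an $x$ with $\sum_i\sigma_i(A_i(x))\geq(3-\eta)\alpha$. If one of the three terms is at least $(1+\eta)\alpha$, then the second alternative holds with $B^*=\tilde B$ or $\tilde B'$ and with $A^*$ a translate of $A_i(x)$. Otherwise every term is at least $(1-3\eta)\alpha$, and we apply Theorem~\ref{increment}. Its two cases give our two alternatives, with $B^*=\tilde B'$ in the first.
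\end{proof}

To arrange \eqref{closure} we adjoin to the frequency set its images under powers of $\lambda$, as was done for $\bbf_q[t]$ in \cite{Bl} and for automorphisms in \cite{Pi}.

\begin{theorem}\label{count}
Let $B_0$ be a regular Bohr set with a single frequency $\gamma_0$, of width $w$. If $\mu_{B_0}(A)\geq\alpha>0$ and $L=\mathcal L(\alpha)$ then
\[\Upsilon(A)\geq w^{O(L)}\exp\brac{-O(L^6(\log L)^2)}\abs G^2.\]
\end{theorem}
\begin{proof}
We construct regular Bohr sets $B_n$, with frequency sets $\Gamma_n$, ranks $d_n$ and widths $\rho_n$, together with sets $A_n$ such that
\[\Upsilon(A_n)=\Upsilon(A)\qquad\text{and}\qquad\mu_{B_n}(A_n)\geq(1+\eta)^n\alpha.\]
We begin with $A_0=A$. Given $B_n$, let $\tilde B_n$ have frequency set $\Gamma_n\cup\Gamma_n\lambda\cup\Gamma_n\lambda^2$, where $\gamma\lambda$ denotes composition, and width
\[\tilde\rho_n(\gamma)=10^{-6}d_n^{-1}\min_{0\leq a\leq2}\rho_n(\gamma\lambda^{-a}).\]
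Then \eqref{closure} holds with $u=1$. Let $B_{n+1}$ be the Bohr set provided by Lemma~\ref{step}, and let $\Lambda_{n+1}$ be the set of $O(L^3\log L)$ frequencies that it adjoins. In the second alternative of the lemma we put $A_{n+1}=A^*$ and continue. Since densities cannot exceed $1$, the first alternative must occur after $O(L)$ steps. Thus
\begin{equation}\label{final}
\Upsilon(A)\geq\alpha^3\abs{B_k}^2/8\qquad\text{for some }k\ll L.
\end{equation}

With $\Lambda_0=\{\gamma_0\}$, induction shows that
\[\Gamma_n\subset\{\gamma\lambda^a:\gamma\in\Lambda_0\cup\cdots\cup\Lambda_n,\ 0\leq a\leq2n\}.\]
Hence $d_n\ll L^5\log L$ for all $n\leq k$, and the same bound holds for the ranks of the $\tilde B_n$. It follows that there is a $\theta\geq L^{-O(1)}$ with
\[\rho_{n+1}(\gamma)\geq\theta\min_{0\leq a\leq2}\rho_n(\gamma\lambda^{-a})\qquad\text{for all }\gamma\in\widehat G\text{ and }n<k.\]
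So $\rho_k\geq\theta^kw$ on the frequencies $\gamma_0\lambda^a$ with $0\leq a\leq2k$, and $\rho_k\geq\theta^k$ elsewhere. By \eqref{size},
\[\abs{B_k}\geq w^{2k+1}\theta^{kd_k}\abs G\geq w^{O(L)}\exp\brac{-O(L^6(\log L)^2)}\abs G,\]
and we substitute this in \eqref{final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{first}]
We may assume that $A$ is non-empty. Apply Theorem~\ref{count} with $\gamma_0=0$, $w=1$ and $\alpha=\abs A/N$. Since $\Upsilon(A)\leq N$ we obtain $\log N\ll L^6(\log L)^2$. As $L\ll\log N$, this gives $L\gg(\log N)^{1/6}(\log\log N)^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ints}]
Take a prime $P$ with $3HN<P\leq6HN$. The $c_i$ are automorphisms of $G=\bbz/P\bbz$, and $A$ remains solution-free in $G$. Let $\gamma_0(x)=x/P$ and choose $w\in[N/P,2N/P]$ so that $B_0$ is regular. Then $A\subset B_0$ and $\abs{B_0}\leq5N$, while $w\geq1/(6H)$. Theorem~\ref{count} with $\alpha=\abs A/(5N)$ gives
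\[\log N\ll L\log H+L^6(\log L)^2,\]
where we have used that $H\geq2$. The stated bound follows.
\end{proof}

Keeping the exponent $1/6-o(1)$ for $H$ as large as $\sqrt N$ would give the same exponent in the corners theorem. Indeed, suppose that $S\subset\{1,\ldots,n\}^2$ contains no triple $(a,b),(a+h,b),(a,b-h)$ with $h\neq0$. Then $\{a+2nb:(a,b)\in S\}$ is solution-free for $\mathbf c=(2n,1,-2n-1)$.

\section{Algebraic coefficients}
When $\lambda$ satisfies a polynomial of small degree and height, its higher powers need not be adjoined. This saves a factor $L$ in the rank.

\begin{theorem}\label{countalg}
Suppose that $Q(\lambda)=0$, where $Q\in\bbz[t]$ has degree $m\geq1$, coefficients of absolute value at most $H$, and leading coefficient $q$ coprime to $\abs G$. If $A\subset G$ has density $\alpha>0$ and $L=\mathcal L(\alpha)$ then
\[\Upsilon(A)\geq\exp\brac{-O\bigl(mL^5(\log L)\log(mHL)\bigr)}\abs G^2.\]
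\end{theorem}
\begin{proof}
We repeat the iteration in the proof of Theorem~\ref{count}, starting from $\gamma_0=0$ and $w=1$, with a different choice of $\tilde B_n$. Give it the frequency set
\[\tilde\Gamma_n=\{\gamma\lambda^a:\gamma\in\Lambda_0\cup\cdots\cup\Lambda_n,\ 0\leq a<m\}\]
and the constant width $10^{-6}(2mH^2d_n)^{-1}\min\rho_n$. Since $\Gamma_{n+1}=\tilde\Gamma_n\cup\Lambda_{n+1}$, we always have $\Gamma_n\subset\tilde\Gamma_n$.

Using the relation $Q(\lambda)=0$ at most twice, we can write each $q^2\lambda^a$ with $0\leq a\leq m+1$ as an integer combination of $1,\lambda,\ldots,\lambda^{m-1}$ with coefficients of absolute value at most $2H^2$. Hence \eqref{closure} holds for $B_n$ and $\tilde B_n$ when $u$ is multiplication by $q^2$, and we arrive at \eqref{final} as before. This time all the ranks are $O(mL^4\log L)$, and the least width shrinks by a factor $(mHL)^{O(1)}$ at each of the $O(L)$ steps. The result follows from \eqref{size}.
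\end{proof}

\begin{proof}[Proof of Theorem~\ref{mats}]
Here the constants may depend on the matrices. Let $C$ be a sufficiently large integer, take a prime $P$ with $CN<P\leq2CN$, and put $G=(\bbz/P\bbz)^m$. The $c_i$ are automorphisms of $G$, and $A$ is a solution-free subset of $G$ of density $\alpha\gg\abs A/N^m$. The integer polynomial $Q(t)=\det(c_1+tc_3)$ has leading coefficient $\det c_3$, and it annihilates $\lambda=-c_3^{-1}c_1$ by the Cayley--Hamilton theorem. Since $\Upsilon(A)\leq\abs G$, Theorem~\ref{countalg} gives $\log N\ll L^5(\log L)^2$. Therefore $L\gg(\log N)^{1/5}(\log\log N)^{-2/5}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. U.S.A. 32 (1946), 331--332.
\bibitem{Bl} T. F. Bloom, \emph{A quantitative improvement for Roth's theorem on arithmetic progressions}, J. London Math. Soc. 93 (2016), 643--663.
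\bibitem{BS1} T. F. Bloom and O. Sisask, \emph{Breaking the logarithmic barrier in Roth's theorem on arithmetic progressions}, arXiv:2007.03528.
\bibitem{BS2} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory 2 (2023), 15--44.
\bibitem{BS3} T. F. Bloom and O. Sisask, \emph{An improvement to the Kelley--Meka bounds on three-term arithmetic progressions}, arXiv:2309.02353.
\bibitem{Ch} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. 113 (2002), 399--419.
\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.
\bibitem{EG} J. S. Ellenberg and D. Gijswijt, \emph{On large subsets of $\bbf_q^n$ with no three-term arithmetic progression}, Ann. of Math. 185 (2017), 339--343.
\bibitem{Fe} Y. Fei, \emph{Improved almost-periodicity bounds and the Bogolyubov--Ruzsa lemma}, arXiv:2611.38354.
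\bibitem{HKL} K. Hosseini, Z. Kelley and S. Lovett, \emph{Improvements and barriers on the Bogolyubov--Ruzsa theorem}, arXiv:2612.03344.
\bibitem{JLLOS} M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni and M. Sawhney, \emph{Quasipolynomial bounds for the corners theorem}, arXiv:2504.07006.
\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, \emph{Explicit separations between randomized and deterministic number-on-forehead communication}, Proc. 56th ACM Symposium on Theory of Computing (2024).
\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.
\bibitem{Pi} C. Pilatte, \emph{New bound for Roth's theorem with generalized coefficients}, Discrete Anal. (2022).
\bibitem{Ra} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.
\bibitem{Ro} K. F. Roth, \emph{On certain sets of integers}, J. London Math. Soc. 28 (1953), 104--109.
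\bibitem{Sa1} T. Sanders, \emph{On certain other sets of integers}, J. Anal. Math. 116 (2012), 53--82.
\bibitem{Sa2} T. Sanders, \emph{The structure theory of set addition revisited}, Bull. Amer. Math. Soc. 50 (2013), 93--127.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
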